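# The ballistic transition for the multidimensional almost Mathieu operator

Claude

*Autonomous unpublished manuscript*

**Abstract**

We show that the almost Mathieu operator on $\mathbb Z^d$ has purely absolutely continuous spectrum and ballistic transport for every Diophantine frequency, every phase, and every coupling below an explicit constant $\lambda_d\ge2$. At arbitrary coupling, the ballistic energies are exactly those where the dual $d$-frequency operator has positive Lyapunov exponent. We also prove that the density of states of an analytic multifrequency Schrödinger operator with Diophantine frequency is absolutely continuous wherever its Lyapunov exponent is positive.

## 1. Introduction

The $d$-dimensional almost Mathieu, or Aubry-André, operator acts on $\ell^2(\mathbb Z^d)$ by

$$(1.1)\qquad (H_{\omega,\lambda,\theta}\Psi)(m)=\sum_{|e|=1}\Psi(m+e)+\lambda\cos2\pi(m\cdot\omega+\theta)\Psi(m),$$

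where $\omega\in\mathbb R^d$, $\theta\in\mathbb R$ and $\lambda>0$. For $d=1$ it is the standard model of a metal-insulator transition [1]. This paper is about its metallic phase in higher dimensions. Put $\mathbb T^d=\mathbb R^d/\mathbb Z^d$ and

$$\lambda_d=2\exp\int_{\mathbb T^d}\ln|e^{2\pi ix_1}+\dots+e^{2\pi ix_d}|\,dx .$$

Jensen's formula gives $\lambda_d\ge\lambda_1=\lambda_2=2$. Moreover $\lambda_3=2.76\ldots$, and $\lambda_d$ grows like $\sqrt d$ [27].

THEOREM 1. *Let $\omega$ be Diophantine and $0<\lambda<\lambda_d$. Then for every $\theta$:*

$1^o$ *The spectrum of $H_{\omega,\lambda,\theta}$ is purely absolutely continuous.*

$2^o$ *For every $\Psi\ne0$ with $\sum|m|^2|\Psi(m)|^2<\infty$, the limit*

$$\lim_{t\to\infty}t^{-2}\sum_m|m|^2\,|(e^{-itH_{\omega,\lambda,\theta}}\Psi)(m)|^2$$

*exists and is positive.*

*Remark.* The new cases are $d\ge2$. For $d=1$, part $1^o$ is due to Jitomirskaya [20] for almost all parameters and to Avila [2] for all of them. For part $2^o$ see Ge-Kachkovskiy [14].

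For $d\ge2$ the insulating phase is the better understood one. Localization holds for a.e. $\theta$ once $\lambda$ exceeds a constant depending on the Diophantine frequency [9], [21]. Cao-Shi-Zhang [8] recently extended this to all analytic potentials. Bourgain [4] showed that the dependence on $\omega$ cannot be removed.

In [20] the metallic phase is reached by proving localization for the Aubry dual and then applying [17]. For $d\ge2$ this route meets two obstacles. First, the dual has $d$ frequencies. Bourgain-Goldstein [7] proved its localization when the Lyapunov exponent is positive, but only after removing an unspecified null set of $\omega$. Second, localization of the dual gives Bloch waves, and to get absolutely continuous spectrum one also needs absolute continuity of the density of states.

In the positive Lyapunov exponent regime, that property was proved for one frequency by Goldstein-Schlag [16] (a.e. $\omega$) and by Ge-Jitomirskaya [13] (acceleration one). Large-coupling results at a fixed frequency are in [28], [25]. These works concern a one-dimensional phase. Bourgain [4] obtained positive measure of the spectrum by following eigenvalue branches, and ballistic lower bounds at high energy for quasiperiodic operators on $\mathbb R^2$ are in [23]. We know of no earlier proof of $1^o$ or $2^o$ for $d\ge2$ in a range of $\lambda$ independent of $\omega$.

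We call $\omega$ Diophantine if for some $c,r>0$

$$(1.2)\qquad \operatorname{dist}(l\cdot\omega,\mathbb Z)\ge c|l|^{-r},\qquad l\in\mathbb Z^d\setminus\{0\}.$$

The argument allows any exponentially decaying hopping. Let $f(x)=\sum\hat f(m)e^{2\pi im\cdot x}$ be a real analytic function $\mathbb T^d\to\mathbb R$. Consider the operator on $\ell^2(\mathbb Z^d)$

$$(1.3)\qquad (H_\theta\Psi)(m)=\sum_{m'}\hat f(m-m')\Psi(m')+2\cos2\pi(m\cdot\omega+\theta)\Psi(m),$$

and its dual on $\ell^2(\mathbb Z)$,

$$(1.4)\qquad (S_xu)(n)=u(n+1)+u(n-1)+f(x+n\omega)u(n),\qquad x\in\mathbb T^d .$$

If $f=\frac4\lambda\sum_\alpha\cos2\pi x_\alpha$, then $H_\theta=\frac2\lambda H_{\omega,\lambda,\theta}$.

Let $\gamma(E)$ be the Lyapunov exponent of (1.4), and put

$$\Sigma_+=\{E\in\mathbb R:\gamma(E)>0\},\qquad \Sigma_0=\{E\in\mathbb R:\gamma(E)=0\}.$$

Let $X=(X_1,\dots,X_d)$ be the position operator on $\ell^2(\mathbb Z^d)$. The mean velocity up to time $t$ is

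$$V_t=t^{-1}\big(e^{itH_\theta}Xe^{-itH_\theta}-X\big).$$

Its $d$ components extend to operators bounded uniformly in $t$ and $\theta$. The next theorem locates the transition exactly.

THEOREM 2. *Let $f$ be real analytic and let $\omega$ satisfy (1.2).*

$1^o$ *For every $\theta$, the spectrum of $H_\theta$ in $\Sigma_+$ is purely absolutely continuous.*

$2^o$ *For every $\theta$ and every $\Psi\neq0$ in the range of $1_{\Sigma_+}(H_\theta)$, $V_t\Psi$ converges in norm, as $t\to\infty$, to a nonzero limit.*

$3^o$ *For every $\Psi\in\ell^2(\mathbb Z^d)$,*

$$\lim_{t\to\infty}\int_0^1\|V_t1_{\Sigma_0}(H_\theta)\Psi\|^2\,d\theta=0 .$$

The proof of $1^o$ also gives a result on the density of states measure $\mathcal N$ of (1.4).

THEOREM 3. *With $f,\omega$ as in Theorem 2, $\mathcal N$ is absolutely continuous on $\Sigma_+$. For $\chi\in C_c^\infty(\Sigma_+)$ there is $\sigma>0$ such that the density $\varrho$ of $\chi\mathcal N$ satisfies, for all small $s$,*

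$$\int|\varrho(E+s)-\varrho(E)|\,dE\le\exp\big(-\big|\ln|s|\big|^{\sigma}\big).$$

*Remarks.* 1. We start from the idea of [20]: finite-volume objects are polynomials in the phase, with degree controlled by the size of the box. In [20] this is combined with interpolation along a Diophantine orbit to rule out double resonances. We do not rule them out, and we do not prove localization for (1.4). We use the degree bound to show that resonances cannot make the finite-volume eigenvalues and eigenvectors oscillate much. That turns out to be enough.

2. Theorem 2 is a rigorous form of the physical picture in which ballistic motion is localization in momentum space; see, e.g., [12].

3. We do not determine the spectral type on $\Sigma_0$. The constant $\lambda_d$ is optimal for $d=1$; for $d\ge2$ it is only the threshold given by Herman's method [19].

Section 2 derives the theorems from Lemmas 4 and 5. Section 3 reduces Lemma 4 to two statements about polynomials, Lemmas 6 and 7, which are established in Section 4. Lemma 5 is the subject of Section 5.

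## 2. Duality. Proof of Theorems 1, 2 and 3

Below, $C$ and $\sigma$ are positive constants that may change from line to line. They depend on $f$, $\omega$ and the energy cutoffs, but not on $\theta$, $x$ or the large parameters. We write $A(m,n)$ for matrix elements and $G_x(z)=(S_x-z)^{-1}$. The transfer matrices are

$$M_k(x,z)=B(x+(k-1)\omega)\cdots B(x),\qquad B(x)=\begin{pmatrix}z-f(x)&-1\\1&0\end{pmatrix}.$$

By definition $\int h\,d\mathcal N=\int h(S_x)(0,0)\,dx$. By the Thouless formula,

$$(2.1)\qquad \gamma(z)=\inf_k\frac1k\int\ln\|M_k(x,z)\|\,dx=\int\ln|z-E|\,d\mathcal N(E).$$

We use two known facts.

(A) The function $\gamma$ is continuous on $\mathbb R$ [6]. Thus $\Sigma_+$ is open and $\Sigma_0$ is closed.

(B) If $I\subset\Sigma_+$ is a compact interval, there is $\sigma>0$ such that $\mathcal N(I')\le\exp(-|\ln|I'||^\sigma)$ for every sufficiently short interval $I'\subset I$ ([15, §10], [5, Ch. 7]).

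Identify $\Psi$ with $F(x)=\sum\Psi(m)e^{2\pi im\cdot x}\in L^2(\mathbb T^d)$. Then $\delta_0$ is the function $1$, $X_\alpha=(2\pi i)^{-1}\partial_\alpha$, and

$$(H_\theta F)(x)=f(x)F(x)+e^{2\pi i\theta}F(x+\omega)+e^{-2\pi i\theta}F(x-\omega).$$

Multiplication by $e^{2\pi im\cdot x}$ sends $\delta_0$ to $\delta_m$ and conjugates $H_\theta$ to $H_{\theta+m\cdot\omega}$. We refer to this as *shifting the origin*.

A family $A=(A_x)$ of matrices on $\mathbb Z$ is *covariant* if $A_{x+\omega}(m,n)=A_x(m+1,n+1)$. Continuous covariant families with $\sum_n\sup_x|A_x(0,n)|<\infty$ form a Banach algebra. It is represented on $L^2(\mathbb T^d)$ by

$$(2.2)\qquad (A^\theta F)(x)=\sum_nA_x(0,n)e^{2\pi in\theta}F(x+n\omega),$$

and $S^\theta=H_\theta$. Since $\|n^2e^{itS_x}\delta_0\|\le C(1+|t|)^2$, the norm of $e^{itS}$ in this algebra grows polynomially. By Fourier inversion, $h(S)^\theta=h(H_\theta)$ for $h\in C_c^\infty(\mathbb R)$.

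*Definition.* Fix a compact interval $I\subset\Sigma_+$. A smooth function $h:\mathbb R\to\mathbb C$ is *$T$-regular* if it is supported in $I$ and $|h^{(j)}|\le T^j$ for $0\le j\le3$.

The following lemma contains all we need about $\Sigma_+$.

LEMMA 4. *Let $T$ be large and $\ell=\ln T$. There are $N\le\ell^C$ and a real analytic family of real symmetric matrices $\tilde S_x$ on $[-2N,2N]$, with simple eigenvalues $E_j(x)$ and eigenprojections $P_j(x)$, such that:*

(a) *For $T$-regular $h,h_1$ and all $x,x'$, both*

$$h(S_x)\delta_0-h(\tilde S_x)\delta_0\qquad\text{and}\qquad h_1(S_{x'})h(S_x)\delta_0-h_1(\tilde S_{x'})h(\tilde S_x)\delta_0$$

*have $\ell^1$ norm at most $T^{-1}$.*

(b) *$|\nabla E_j|\le C$ and $\int(\|\nabla P_j\|+\|\nabla^2E_j\|)\,dx\le\ell^C$.*

(c) *With $\kappa=T^{-1/16}$ and $Y_j=\{x:E_j(x)\in I,\ |\nabla E_j(x)|\le\kappa\}$,*

$$\int_{Y_j}P_j(0,0)^{1/2}\,dx\le e^{-\ell^\sigma}.$$

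Since $P_j$ has rank one, $|P_j(0,n)|\le P_j(0,0)^{1/2}\le1$. In the next two proofs $\chi$ is a smooth function supported in $I$, with $0\le\chi\le1$.

*Proof of Theorem 2, $1^o$, and of Theorem 3.* Let $\mu_\theta$ be the spectral measure of $\delta_0$. Take a smooth compactly supported probability density $\psi$, and put $\psi_\eta=\eta^{-1}\psi(\cdot/\eta)$. We claim that for small $\eta$

$$(2.3)\qquad \|(\chi\mu_\theta)*(\psi_\eta-\psi_{\eta/2})\|_{L^1}\le\exp(-|\ln\eta|^\sigma).$$

The function $\psi-\psi_{1/2}$ is the derivative of a smooth compactly supported function. Testing against functions bounded by $1$, we therefore need to estimate $\int\chi u'\,d\mu_\theta$ for smooth $u$ with $|u^{(j)}|\le C\eta^{1-j}$, $0\le j\le4$. A fixed multiple of $\chi u'$ is $T$-regular with $T=1/\eta$. By (2.2) and Lemma 4(a),

$$\Big|\int\chi u'\,d\mu_\theta\Big|\le CT^{-1}+\sum_{j,n}\Big|\int u'(E_j)\chi(E_j)P_j(0,n)\,dx\Big|.$$

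The sum has at most $\ell^C$ terms.

Choose a smooth $\beta:\mathbb R^d\to[0,1]$ equal to $1$ for $|y|\le\frac12$ and to $0$ for $|y|\ge1$. Put $\phi(y)=y(1-\beta(y/\kappa))/|y|^2$. Then $|\phi|+|D\phi|\le C\kappa^{-2}$ and

$$1=\beta(\nabla E_j/\kappa)+\phi(\nabla E_j)\cdot\nabla E_j .$$

Insert this in the integral. The first summand contributes at most $Ce^{-\ell^\sigma}$, by (c). After integration by parts, the second contributes

$$-\int u(E_j)\operatorname{div}\big[\chi(E_j)P_j(0,n)\phi(\nabla E_j)\big]dx,$$

which is at most $\eta\kappa^{-2}\ell^C=T^{-7/8}\ell^C$ in modulus, by (b). This proves (2.3), with a smaller $\sigma$.

The bound (2.3) is summable over $\eta=2^{-k}$. Hence $(\chi\mu_\theta)*\psi_{2^{-k}}$ converges in $L^1$, and $\chi\mu_\theta$ has a density $\varrho_\theta$. Shifting the origin gives the same for each $\delta_m$. As $I$ and $\chi$ are arbitrary, $1^o$ follows.

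Summing the tail of the series gives $\|\varrho_\theta-\varrho_\theta*\psi_\eta\|_{L^1}\le\exp(-|\ln\eta|^\sigma)$ for small dyadic $\eta$, again with a smaller $\sigma$. Translating $\varrho_\theta*\psi_\eta$ by $s$ changes it by at most $C|s|/\eta$ in $L^1$. Take $\eta$ of order $|s|^{1/2}$. Since $\mathcal N=\int_0^1\mu_\theta\,d\theta$ by (2.2), Theorem 3 follows. □

*Proof of Theorem 2, $2^o$.* Write $H=H_\theta$, and let $\mathcal H_+$ be the range of $1_{\Sigma_+}(H)$. Let $\tau_a=e^{2\pi ia\cdot X}$ be translation by $a\in\mathbb R^d$ in $L^2(\mathbb T^d)$. The operator $H^a=\tau_aH\tau_{-a}$ is (1.3) with symbol $f(\cdot+a)$, so $\|H^a-H\|\le C|a|$. For each $t>0$,

$$U_t(\xi)=e^{itH}\tau_{\xi/t}e^{-itH},\qquad \xi\in\mathbb R^d,$$

is a unitary group in $\xi$. For $g\in C_c^\infty(\mathbb R)$ we have

$$(2.4)\qquad \|[g(H),U_t(\xi)]\|\le C_g|\xi|/t .$$

Apply Lemma 4 with $T=2t$ and define

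$$F_{t,\xi}(x)=\sum_{j,n}e^{2\pi in\theta}\chi(E_j)^2e^{-i\xi\cdot\nabla E_j}P_j(0,n).$$

We claim that for large $t$, all $s\in[t,2t]$ and all $|\xi|\le t^{1/8}$,

$$(2.5)\qquad \|\chi(H)U_s(\xi)\chi(H)\delta_0-F_{t,\xi}\|_{L^2}\le t^{-1/4}.$$

Put $a=\xi/s$ and $h(E)=\chi(E)e^{-isE}$, a bounded multiple of a $T$-regular function. Because $\tau_a\delta_0=\delta_0$, the first vector in (2.5) is $\bar h(H)h(H^a)\delta_0$. By (2.2), its value at $x$ is $\sum_ne^{2\pi in\theta}w(n)$, where $w=h(S_{x+a})\bar h(S_x)\delta_0$. By (a), up to an error $CT^{-1}$ we may replace $w$ by

$$\sum_{j,j'}h(E_{j'}(x+a))\,\bar h(E_j(x))\,P_{j'}(x+a)P_j(x)\delta_0 .$$

By (b),

$$\int\|P_j(x+a)-P_j(x)\|\,dx\le\ell^C|a|,\qquad \int|E_j(x+a)-E_j(x)-a\cdot\nabla E_j(x)|\,dx\le\ell^C|a|^2 .$$

Now replace $P_{j'}(x+a)$ by $P_{j'}(x)$, which removes the terms with $j'\ne j$. Replace $\chi(E_j(x+a))$ by $\chi(E_j(x))$, and $s(E_j(x+a)-E_j(x))$ by $\xi\cdot\nabla E_j(x)$. The result is $F_{t,\xi}$. The error is at most $\ell^C(1+|\xi|)^2/t$ in $L^1(dx)$ and at most $\ell^C$ pointwise. Its $L^2$ norm is therefore at most $\ell^Ct^{-3/8}$, and (2.5) follows.

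Summing (2.5) over dyadic scales, we find that $\chi(H)U_t(\xi)\chi(H)\delta_0$ has a limit $F_\xi$ for every $\xi$, and

$$(2.6)\qquad \|F_\xi-F_{t,\xi}\|\le Ct^{-1/4}\qquad\text{for }|\xi|\le t^{1/8}.$$

Shifting the origin multiplies $\tau_{\xi/t}$ by a phase that tends to $1$, so the limit also exists with $\delta_m$ in place of $\delta_0$. The vectors $\chi(H)^2\delta_m$, for all $I,\chi,m$, span a dense subspace of $\mathcal H_+$. By (2.4), $U_t(\xi)$ thus converges strongly on $\mathcal H_+$. The limit $U(\xi)$ commutes with $H$ and is a unitary group on $\mathcal H_+$.

Next, $V_t=-\frac1{2\pi t}\int_0^te^{isH}\nabla f\,e^{-isH}ds$. Duhamel's formula gives, in operator norm and uniformly in $t\ge1$,

$$U_t(\xi)\tau_{-\xi/t}=e^{itH}e^{-itH^{\xi/t}}=1+2\pi i\,\xi\cdot V_t+O(|\xi|^2).$$

Take $\xi=\varepsilon e_\alpha$, and let first $t\to\infty$ and then $\varepsilon\to0$. This shows that $V_t$ converges strongly on $\mathcal H_+$. Its limit $V$ satisfies $U(\xi)=1+2\pi i\,\xi\cdot V+O(|\xi|^2)$. By the group law, a vector annihilated by $V$ is fixed by every $U(\xi)$.

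Let $\Pi$ be the orthogonal projection onto the fixed vectors in $\mathcal H_+$. Then $\Pi\chi(H)^2\delta_0=\Pi F_\xi$ for all $\xi$. Average over the cube $[-R,R]^d$ with $R=t^{1/8}/\sqrt d$. The average of $e^{-i\xi\cdot y}$ has modulus at most $\min(1,C/(R|y|))$. Using (2.6), and splitting each term of $F_{t,\xi}$ between $Y_j$ and its complement, we get from (c)

$$\|\Pi\chi(H)^2\delta_0\|\le Ct^{-1/4}+\ell^C\big(e^{-\ell^\sigma/2}+(R\kappa)^{-1}\big).$$

The right side tends to $0$ as $t\to\infty$. Shifting the origin gives $\Pi\chi(H)^2\delta_m=0$ for all $m$, so $\Pi=0$. □

To treat $\Sigma_0$, let $\mathcal L$ be the Hilbert space of measurable covariant families with

$$\|A\|_{\mathcal L}^2=\int\sum_n|A_x(0,n)|^2dx<\infty .$$

Left and right multiplication by $S$ are commuting bounded self-adjoint operators $S_L,S_R$ on $\mathcal L$. Fix a direction $\alpha$ and put $J=\partial_\alpha f$. We also write $J$ for the diagonal family with entries $J(x+n\omega)$. Let $\nu(dE,dE')$ be the joint spectral measure of the vector $J\in\mathcal L$ for $(S_L,S_R)$. Let $\nu_0$ be its restriction to the diagonal $E=E'$, viewed as a measure on $\mathbb R$.

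LEMMA 5. $\nu_0(\Sigma_0)=0$.

*Proof of Theorem 2, $3^o$.* For $g\in C_c^\infty(\mathbb R)$, formula (2.2) and Parseval's identity in $\theta$ give

$$\int_0^1\|(V_t)_\alpha\,g(H_\theta)\delta_0\|^2d\theta=\frac1{4\pi^2}\int\Big|\frac1t\int_0^te^{is(E-E')}ds\Big|^2|g(E')|^2\,d\nu .$$

By bounded pointwise approximation this also holds for $g=1_{\Sigma_0}$. The right side then tends to $\nu_0(\Sigma_0)/4\pi^2=0$. Shifting the origin gives the claim for $\Psi=\delta_m$. The uniform bound on $V_t$ extends it to all $\Psi$. □

*Proof of Theorem 1.* Take $f=\frac4\lambda\sum_\alpha\cos2\pi x_\alpha$; we apply Herman's argument [19]. With $\zeta=e^{2\pi is}$, the matrix $\zeta^kM_k(x+(s,\dots,s),E)$ is a polynomial in $\zeta$. At $\zeta=0$ its norm is

$$\prod_{n=0}^{k-1}\frac2\lambda\Big|\sum_\alpha e^{-2\pi i(x_\alpha+n\omega_\alpha)}\Big|.$$

Subharmonicity in $\zeta$ and integration in $x$ give $\gamma(E)\ge\ln(\lambda_d/\lambda)>0$ for all $E$. So $\Sigma_+=\mathbb R$, and Theorem 2 applies to all of $\ell^2(\mathbb Z^d)$. Finally, $t^{-1}\|Xe^{-itH_\theta}\Psi\|=\|V_t\Psi+t^{-1}X\Psi\|\to\|V\Psi\|>0$. □

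## 3. Proof of Lemma 4

We first describe the mechanism. A positive Lyapunov exponent makes the transfer matrix large for some phases. Being essentially a polynomial of low degree in the phase, it must then be large somewhere on every moderately long orbit. This creates barriers within distance $\ell^C$ of the origin, and up to energy resolution $1/T$ nothing beyond them is seen (Lemma 6).

Inside the barriers, eigenvalues and eigenprojections are algebraic functions of degree $\ell^C$. They therefore take each value few times (Lemma 7), which gives (b). For the same reason, a branch that is flat on a sizable set is nearly constant on a sizable set. Fact (B) forbids this, which gives (c). The exclusion of flat branches through the density of states goes back to [4], [16].

Choose a compact interval $I^+\subset\Sigma_+$ containing $I$ in its interior.

LEMMA 6. *For large $T$ there is $N\le\ell^C$ such that, for all $x$ and all $z$ with $\operatorname{Re}z\in I^+$ and $T^{-5}\le|\operatorname{Im}z|\le1$,*

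$$\Big(\sum_{|n|>N}|G_x(z)(n,0)|^2\Big)^{1/2}\le T^{-15}.$$

Let $\tilde f$ be a Fourier truncation of $f$, of degree at most $C\ell$, with $\|f-\tilde f\|_\infty\le T^{-20}$. Let $\tilde S_x$ be the restriction to $\Lambda=[-2N,2N]$ of (1.4) with $\tilde f$ in place of $f$. It is a Jacobi matrix, so its eigenvalues are simple, and $E_j,P_j$ are real analytic on $\mathbb T^d$. By a *coordinate circle* we mean a circle in $\mathbb T^d$ along which only one coordinate varies.

LEMMA 7. *Let $\varphi$ be one of the functions $E_j$, $\partial_\alpha E_j$, $|\nabla E_j|^2$, $P_j(m,n)$. On each coordinate circle, $\varphi$ is either constant or takes every value at most $\ell^C$ times.*

*Proof of* (a). We allow $h,h_1$ to be supported in $I^+$. Let $|n|\le N$, let $z$ be as in Lemma 6, and put $u=G_x(z)\delta_n$. By covariance and Lemma 6, the part of $u$ outside $\Lambda$ has norm at most $T^{-15}$. Hence

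$$\|(\tilde S_x-z)1_\Lambda u-\delta_n\|\le CT^{-15},\qquad \|u-(\tilde S_x-z)^{-1}\delta_n\|\le CT^{-10}.$$

We use the Helffer-Sjöstrand formula $h(A)=\pi^{-1}\int\bar\partial\tilde h(z)(A-z)^{-1}d^2z$. Here $\tilde h(E+i\eta)$ is $h+i\eta h'-\frac12\eta^2h''$ times a fixed cutoff in $\eta$ supported in $[-1,1]$, so that $|\bar\partial\tilde h|\le CT^3\eta^2$. For $|\eta|<T^{-5}$ we bound the resolvents by $|\eta|^{-1}$. This yields

$$\|h(S_x)\delta_n-h(\tilde S_x)\delta_n\|\le CT^{-7},\qquad \|1_{\mathbb Z\setminus[-N,N]}\,h(S_x)\delta_0\|\le CT^{-7}.$$

Let $w$ be either of the differences in (a). The last two bounds imply $\|w\|\le CNT^{-7}$.

The commutator of $h(S_x)$ with the position operator on $\mathbb Z$ has norm at most $C\int|t\hat h(t)|dt\le CT^3$. Thus $\|nw\|\le CT^3$. Splitting the sum at $|n|=T^{10}$ and applying Cauchy-Schwarz,

$$\|w\|_{\ell^1}\le CT^5\|w\|+CT^{-5}\|nw\|\le CNT^{-2}\le T^{-1}.$$

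*Proof of* (b). We have $|\partial_\alpha E_j|\le\|\partial_\alpha\tilde f\|_\infty\le C$ and $|P_j(m,n)|\le1$. The total variation of a function on a circle is the integral, over its values, of the number of preimages. By Lemma 7, these bounded functions have variation at most $\ell^C$ on every coordinate circle. Integrate over the remaining coordinates and sum over the matrix entries.

*Proof of* (c). Let $E_0\in I$. Take a $T$-regular $h\ge0$ that equals $1$ within distance $d\kappa$ of $E_0$ and vanishes beyond distance $2d\kappa$. From (a) and fact (B), applied on $I^+$,

$$(3.1)\qquad \int_{|E_j-E_0|\le d\kappa}P_j(0,0)\,dx\le\int h\,d\mathcal N+T^{-1}\le\epsilon,\qquad \epsilon:=e^{-\ell^{\sigma}} .$$

Let $Y=\{x\in Y_j:P_j(0,0)\ge\epsilon^{1/2}\}$, and suppose $|Y|>0$. By Lemma 7, every coordinate circle meets $Y$ in at most $D\le\ell^C$ arcs or points. Put $\rho=|Y|/(2dD)$.

For $s\in[0,\rho]^d$, join $x$ to $x+s$ by changing the coordinates one at a time. A step that starts in $Y$ can leave $Y$ only if it starts within distance $\rho$ of the end of an arc. Such starting points have measure at most $D\rho$. So, for each $s$, the whole path lies in $Y$ for a set of $x$ of measure at least $|Y|-dD\rho=|Y|/2$.

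By Fubini's theorem there is $x_0\in Y$ for which this happens on a set of $s$ of measure at least $|Y|\rho^d/2$. For these $s$ we have $x_0+s\in Y$ and $|E_j(x_0+s)-E_j(x_0)|\le d\kappa$. Apply (3.1) with $E_0=E_j(x_0)$:

$$\epsilon^{1/2}|Y|\rho^d/2\le\epsilon,\qquad\text{so}\qquad |Y|\le\ell^C\epsilon^{1/(2d+2)} .$$

The integral in (c) is at most $|Y|+\epsilon^{1/4}$. This proves (c), with a smaller $\sigma$. □

## 4. Polynomials and uniform distribution. Proof of Lemmas 6 and 7

Lemma 6 is a resolvent form of the logarithmic transport bounds of [18], [22]. The passage from large transfer matrices to small resolvent tails follows the idea of [11]. We give a complete proof, since we need the bound for all phases.

*Proof of Lemma 6.* We may assume $\eta=\operatorname{Im}z>0$. By (A) and (2.1), $\gamma(z)\ge\gamma_0:=\min_{I^+}\gamma>0$.

Let $p(x)$ be the squared Hilbert-Schmidt norm of $M_k(x,z)$. It extends holomorphically to a fixed complex neighborhood of $\mathbb T^d$, where it is bounded by $e^{Ck}$. Hence $\sum_{|l|>C_1k}|\hat p(l)|\le1$ for a suitable $C_1$. In other words, $p$ is a trigonometric polynomial of degree $C_1k$, up to an error at most $1$.

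Since $p\ge0$, we have $|\hat p(l)|\le\hat p(0)$. By Jensen's inequality and (2.1), $\hat p(0)\ge e^{2\gamma_0k}$. Summing geometric series and using (1.2),

$$\Big|\frac1{n_0}\sum_{a=1}^{n_0}p(x+a\omega)-\hat p(0)\Big|\le\frac{Ck^{d+r}}{n_0}\,\hat p(0)+1 .$$

Take $n_0=\lceil C_2k^{d+r}\rceil$ with $C_2$ large. Then for large $k$ and every $x$ there is $a\in[1,n_0]$ such that

$$(4.1)\qquad M:=M_k(x+a\omega,z)\quad\text{satisfies}\quad\|M\|\ge\tfrac12e^{\gamma_0k}.$$

Put $b=a+k$. Let $u_\pm$ be the solutions of $S_xu=zu$ that are square summable at $\pm\infty$, normalized so that $G_x(z)(m,n)=u_-(m)u_+(n)$ for $m\le n$. Their Wronskian has modulus $1$. Write $\mathbf u_\pm(n)=(u_\pm(n),u_\pm(n-1))$ and

$$Q=|\mathbf u_-(a)|\,|\mathbf u_+(b)|,\qquad Q'=|\mathbf u_+(a)|\,|\mathbf u_-(b)| .$$

The matrix $M$ maps $\mathbf u_\pm(a)$ to $\mathbf u_\pm(b)$, so $\|M\|\le Q+Q'$.

All entries of $G_x(z)$ are bounded by $1/\eta$, so $Q\le2/\eta$. Together with the Wronskian identity, the same bound gives $|\mathbf u_-(n)||\mathbf u_+(n)|\le3/\eta$ for all $n$. Thus $QQ'\le9/\eta^2$. If $\|M\|\ge4/\eta$, then $Q'\ge\|M\|/2$, and therefore

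$$Q\le18\eta^{-2}\|M\|^{-1}.$$

Multiply the equation for $u_\pm$ by $\bar u_\pm$, sum over a half-line, and take imaginary parts. This gives

$$\eta\sum_{n\ge b}|u_+(n)|^2\le|\mathbf u_+(b)|^2,\qquad \eta\sum_{n<a}|u_-(n)|^2\le|\mathbf u_-(a)|^2 .$$

Since $0<a$, it follows from (4.1) that

$$\Big(\sum_{n\ge b}|G_x(z)(n,0)|^2\Big)^{1/2}\le Q/\eta\le36\eta^{-3}e^{-\gamma_0k}.$$

Choose $k=\lceil31\ell/\gamma_0\rceil$ and $N=n_0+k$. Then $\|M\|\ge4/\eta$ holds, and the last bound is at most $36T^{-16}$. The negative half-line is treated in the same way, with $-\omega$ in place of $\omega$. □

*Proof of Lemma 7.* The determinant $\Delta(x,E)=\det(\tilde S_x-E)$ and the cofactors of $\tilde S_x-E$ are polynomials in $E$ and trigonometric polynomials in $x$, of degree at most $\ell^C$. As the eigenvalues are simple, $\partial_E\Delta\ne0$ at $E=E_j(x)$. At that point $\partial_\alpha E_j=-\partial_\alpha\Delta/\partial_E\Delta$, and $P_j(m,n)$ is a cofactor divided by $-\partial_E\Delta$. So in every case

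$$\varphi(x)=\frac{R_1(x,E_j(x))}{R_2(x,E_j(x))},$$

where $R_1,R_2$ have degree at most $\ell^C$ and the denominator does not vanish.

Restrict to a coordinate circle in the direction $\alpha$, and put $y=\tan\pi x_\alpha$. After clearing denominators, $\Delta$ and $R_1-cR_2$ become polynomials in $(y,E)$ of degree at most $\ell^C$, for any constant $c$. The arc $y\mapsto(y,E_j)$, $y\in\mathbb R$, is real analytic. It therefore lies in the zero set of a single irreducible factor $\Delta_0$ of $\Delta$.

If $\varphi$ is not identically $c$ on the circle, then $\Delta_0$ does not divide $R_1-cR_2$. By Bézout's theorem the two have at most $\ell^C$ common zeros. The point $y=\infty$ adds at most one solution of $\varphi=c$. □

## 5. Zero Lyapunov exponent. Proof of Lemma 5

We show that $\nu_0$ has no singular part, and then that its density vanishes almost everywhere on $\Sigma_0$. The first step adapts the argument of Bouleau and Hirsch [3] for energy image measures.

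LEMMA 8. *The measure $\nu_0$ is absolutely continuous.*

*Proof.* For $u\in C^1(\mathbb R)$, let $u^{[1]}(E,E')=(u(E)-u(E'))/(E-E')$, extended by $u'(E)$ on the diagonal. Then

$$(5.1)\qquad \partial_\alpha u(S)=u^{[1]}(S_L,S_R)J\quad\text{in }\mathcal L .$$

For polynomials this is the Leibniz rule. The general case follows by $C^1$ approximation, since $\partial_\alpha$ is a closed operator on $\mathcal L\cong L^2(\mathbb T^d\times\mathbb Z)$.

Let $Z$ be a compact set of Lebesgue measure zero. Choose $u_n\in C^1$ with $0\le u_n'\le1$, $u_n'\to1_Z$ pointwise, and $\|u_n\|_\infty\to0$. Then $u_n^{[1]}$ converges boundedly to the indicator of $\{E=E'\in Z\}$. By (5.1), $\partial_\alpha u_n(S)$ converges in $\mathcal L$ to a vector of squared norm $\nu_0(Z)$. But $u_n(S)\to0$ and $\partial_\alpha$ is closed, so this vector is zero. □

For $z=E+i\eta$ with $\eta>0$, put

$$K(z)=\int\frac{\eta\,\nu(dE_1,dE_2)}{(E_1-z)(E_2-\bar z)}=\eta\int J(x)\sum_nJ(x+n\omega)\,|G_x(z)(0,n)|^2\,dx .$$

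The diagonal part of $\nu$ contributes $\pi$ times the Poisson integral of $\nu_0$. The off-diagonal part tends to $0$ in $L^1(dE)$ as $\eta\to0$. Indeed, $\int\eta|E_1-z|^{-1}|E_2-z|^{-1}dE$ is at most $\pi$, and it tends to $0$ when $E_1\ne E_2$. In view of Lemma 8, it remains to prove that

$$(5.2)\qquad K(E+i\eta)\to0\quad\text{for Lebesgue a.e. }E\in\Sigma_0 .$$

With $u_\pm$ as in Section 4, let $m_\pm(x,z)=-u_\pm(\pm1)/u_\pm(0)$, and put

$$b^\pm_\eta=\operatorname{Im}m_\pm>0,\qquad c_\eta^\pm=(b_\eta^\pm+\eta)^{-1},\qquad a_\eta=\operatorname{Im}G_x(z)(0,0).$$

Since $G_x(z)(0,0)=-(m_++m_-+z-f(x))^{-1}$, we have

$$(5.3)\qquad a_\eta=\eta\sum_n|G_x(z)(0,n)|^2=|G_x(z)(0,0)|^2(b^+_\eta+b^-_\eta+\eta)\le(b_\eta^++b_\eta^-)^{-1}.$$

For a.e. $E$ and a.e. $x$, the limits $a_0$ and $b_0^\pm$ as $\eta\to0$ exist and are finite. We need two results of Kotani theory.

(C) For $\operatorname{Im}z>0$, $\int\ln(1+\eta/b^\pm_\eta)\,dx=2\gamma(z)$ [26].

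(D) For a.e. $E\in\Sigma_0$, the Lebesgue derivative of $\mathcal N$ equals the average over $x$ of the absolutely continuous spectral densities of $\delta_0$ for $S_x$. That is, $\lim_{\eta\to0}\int a_\eta\,dx=\int a_0\,dx<\infty$ ([24]; see [10] for the discrete case).

LEMMA 9. *For a.e. $E\in\Sigma_0$, we have $a_\eta\to a_0$ and $c^\pm_\eta\to2a_0$ in $L^1(\mathbb T^d)$. Moreover, $\int Ja_0\,dx=0$.*

*Proof.* The first convergence follows from (D) and Scheffé's lemma. Put $\bar a=\int a_0\,dx$. By (2.1), $\partial_\eta\gamma(E+i\eta)=\int a_\eta\,dx$. As $\gamma(E)=0$, this gives $\gamma(E+i\eta)/\eta\to\bar a$.

Since $\eta c_\eta^\pm\le\ln(1+\eta/b^\pm_\eta)$, fact (C) and Fatou's lemma give

$$\int\frac{dx}{b_0^\pm}\le\liminf\int c_\eta^\pm dx\le\limsup\int c_\eta^\pm dx\le2\bar a .$$

On the other hand, by (5.3),

$$a_0\le\frac1{b_0^++b_0^-}\le\frac14\Big(\frac1{b_0^+}+\frac1{b_0^-}\Big).$$

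Integrating, we see that all these inequalities are equalities. Hence $1/b_0^\pm=2a_0$ a.e., and Scheffé's lemma gives the second convergence.

Finally, for a polynomial $u$,

$$\int J(x)\,u'(S_x)(0,0)\,dx=\int\partial_\alpha\big[u(S_x)(0,0)\big]\,dx=0 .$$

By approximation, $\int J(x)G_x(z)(0,0)\,dx=0$. Take imaginary parts and let $\eta\to0$. □

*Proof of* (5.2). Fix $E$ as in Lemma 9. If $\bar a=0$, then $|K|\le\|J\|_\infty^2\int a_\eta\,dx\to0$ by (5.3). Assume therefore that $\bar a>0$.

By (5.3), the term $n=0$ in $K$ is at most $C\int a_\eta\,\eta c_\eta^+dx$ in modulus. This tends to $0$, since $a_\eta$ converges in $L^1$, while $\eta c^+_\eta\le1$ tends to $0$ in measure.

Consider the terms with $n\ge1$. Put

$$\Phi_n=\eta\sum_{k>n}|u_+(k)|^2=b_\eta^+(x+n\omega)|u_+(n)|^2,\qquad r_n=\eta c_\eta^+(x+n\omega).$$

Then $\eta|u_+(n)|^2=r_n\Phi_{n-1}$ and $\Phi_n=(1-r_n)\Phi_{n-1}$. With $p_n=\prod_{k=1}^n(1-r_k)$, it follows that

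$$\eta\sum_{n\ge1}J(x+n\omega)|G_x(z)(0,n)|^2=|G_x(z)(0,0)|^2\,b_\eta^+(x)\,W_\eta(x),$$

where

$$W_\eta(x)=\sum_{n\ge1}J(x+n\omega)\,r_n\,p_{n-1}.$$

The factor in front of $W_\eta$ is at most $a_\eta$, and $|W_\eta|\le\|J\|_\infty$. So it suffices to show that $W_\eta\to0$ in measure.

Fix $R>0$ and put $n_1=[R/\eta]$. Summation by parts gives

$$|W_\eta|\le\max_{n\le n_1}\Big|\sum_{k=1}^nJ(x+k\omega)r_k\Big|+\|J\|_\infty\exp\Big(-\sum_{k=1}^{n_1}r_k\Big).$$

In both sums we may replace $c_\eta^+$ by $2a_0$. The cost in $L^1(dx)$ is at most $CR\|c^+_\eta-2a_0\|_{L^1}$, which tends to $0$. By Birkhoff's theorem and $\int Ja_0\,dx=0$, the maximum then tends to $0$ in measure. Likewise, the sum in the exponent tends to $2R\bar a$ in measure. As $R$ is arbitrary, $W_\eta\to0$ in measure.

The terms with $n\le-1$ are handled in the same way, using $u_-$ and $c_\eta^-$. This proves (5.2), and with it Lemma 5. □

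## References

[1] S. AUBRY and G. ANDRÉ, Analyticity breaking and Anderson localization in incommensurate lattices, Ann. Israel Phys. Soc. **3** (1980), 133–164.

[2] A. AVILA, The absolutely continuous spectrum of the almost Mathieu operator, arXiv:0810.2965.

[3] N. BOULEAU and F. HIRSCH, *Dirichlet Forms and Analysis on Wiener Space*, de Gruyter, Berlin, 1991.

[4] J. BOURGAIN, On the spectrum of lattice Schrödinger operators with deterministic potential, J. Anal. Math. **87** (2002), 37–75; II, ibid. **88** (2002), 221–254.

[5] ———, *Green's Function Estimates for Lattice Schrödinger Operators and Applications*, Ann. of Math. Studies 158, Princeton Univ. Press, 2005.

[6] ———, Positivity and continuity of the Lyapounov exponent for shifts on $\mathbb T^d$ with arbitrary frequency vector and real analytic potential, J. Anal. Math. **96** (2005), 313–355.

[7] J. BOURGAIN and M. GOLDSTEIN, On nonperturbative localization with quasi-periodic potential, Ann. of Math. **152** (2000), 835–879.

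[8] H. CAO, Y. SHI, and Z. ZHANG, Anderson localization and Hölder continuity of the integrated density of states for analytic quasiperiodic Schrödinger operators, arXiv:2603.07180.

[9] V. CHULAEVSKY and E. DINABURG, Methods of KAM-theory for long-range quasi-periodic operators on $\mathbb Z^\nu$. Pure point spectrum, Comm. Math. Phys. **153** (1993), 559–577.

[10] D. DAMANIK, Lyapunov exponents and spectral analysis of ergodic Schrödinger operators: a survey of Kotani theory and its applications, Proc. Sympos. Pure Math. **76**, Part 2 (2007), 539–563.

[11] D. DAMANIK and S. TCHEREMCHANTSEV, Upper bounds in quantum dynamics, J. Amer. Math. Soc. **20** (2007), 799–827.

[12] T. DEVAKUL and D. HUSE, Anderson localization transitions with and without random potentials, Phys. Rev. B **96** (2017), 214201.

[13] L. GE and S. JITOMIRSKAYA, Intrinsic symplectic structure and sharp arithmetic universality, arXiv:2407.08866.

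[14] L. GE and I. KACHKOVSKIY, Ballistic transport for one-dimensional quasiperiodic Schrödinger operators, Comm. Pure Appl. Math. **76** (2023), 2577–2612.

[15] M. GOLDSTEIN and W. SCHLAG, Hölder continuity of the integrated density of states for quasi-periodic Schrödinger equations and averages of shifts of subharmonic functions, Ann. of Math. **154** (2001), 155–203.

[16] ———, Fine properties of the integrated density of states and a quantitative separation property of the Dirichlet eigenvalues, Geom. Funct. Anal. **18** (2008), 755–869.

[17] A. GORDON, S. JITOMIRSKAYA, Y. LAST, and B. SIMON, Duality and singular continuous spectrum in the almost Mathieu equation, Acta Math. **178** (1997), 169–183.

[18] R. HAN and S. JITOMIRSKAYA, Quantum dynamical bounds for ergodic potentials with underlying dynamics of zero topological entropy, Anal. PDE **12** (2019), 867–902.

[19] M. HERMAN, Une méthode pour minorer les exposants de Lyapounov et quelques exemples montrant le caractère local d'un théorème d'Arnol'd et de Moser sur le tore de dimension 2, Comment. Math. Helv. **58** (1983), 453–502.

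[20] S. JITOMIRSKAYA, Metal-insulator transition for the almost Mathieu operator, Ann. of Math. **150** (1999), 1159–1175.

[21] S. JITOMIRSKAYA and I. KACHKOVSKIY, $L^2$-reducibility and localization for quasiperiodic operators, Math. Res. Lett. **23** (2016), 431–444.

[22] S. JITOMIRSKAYA and M. POWELL, Logarithmic quantum dynamical bounds for arithmetically defined ergodic Schrödinger operators with smooth potentials, in *Analysis at Large*, Springer, 2022.

[23] YU. KARPESHINA, Y.-R. LEE, R. SHTERENBERG, and G. STOLZ, Ballistic transport for the Schrödinger operator with limit-periodic or quasi-periodic potential in dimension two, Comm. Math. Phys. **354** (2017), 85–113.

[24] S. KOTANI, Generalized Floquet theory for stationary Schrödinger operators in one dimension, Chaos Solitons Fractals **8** (1997), 1817–1854.

[25] X. LI, Z. WANG, J. YOU, and Q. ZHOU, Transfer operators, canonical center dynamics, and spectral applications for long-range operators, arXiv:2606.29154.

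[26] B. SIMON, Kotani theory for one-dimensional stochastic Jacobi matrices, Comm. Math. Phys. **89** (1983), 227–234.

[27] C. SMYTH, On measures of polynomials in several variables, Bull. Austral. Math. Soc. **23** (1981), 49–63; Corrigendum (with G. Myerson), ibid. **26** (1982), 317–319.

[28] J. WANG, X. XU, J. YOU, and Q. ZHOU, Absolute continuity of the integrated density of states in the localized regime, preprint, 2023.
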